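\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\oo}{o}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\Res}{Res}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\title{Linear statistics and Gram's law for the zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove unconditionally that Gram's law holds for a positive proportion of the Gram intervals: each of these contains exactly one zero of Hardy's function. The proof uses approximate explicit formulas, derived from the Helffer-Sj\"ostrand calculus, for test functions which oscillate at the mean spacing of the zeros. On the Riemann hypothesis the proportion is at least $1/20$.
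\end{abstract}

\section{Introduction}

When Gram \cite{Gra} computed the first zeros of $\zeta$ in 1903, he found that they alternate with an explicit sequence. Let $\vartheta(t)=\im\log\Gamma(\frac14+\frac{\ii t}2)-\frac t2\log\pi$, so that Hardy's function $Z(t)=e^{\ii\vartheta(t)}\zeta(\frac12+\ii t)$ is real, and define the Gram points $g_n>7$ by
$$
\vartheta(g_n)=\pi n .
$$
Following Hutchinson \cite{Hut}, one says that \emph{Gram's law} holds for the interval $(g_n,g_{n+1}]$ if $Z$ has exactly one zero there. Random matrix theory predicts that this happens for about $66\%$ of the intervals \cite{Fuj,HH}.

The exceptions to the law are better understood than the law itself. Hutchinson found the first ones, and Titchmarsh \cite{Tit35} proved that there are infinitely many. They occur with positive frequency, as announced by Selberg \cite{Sel}; see \cite{Tru,Kor} for proofs and for the history. In the other direction, Titchmarsh showed that infinitely many Gram intervals contain \emph{at least} one zero of $Z$ \cite[\S10.6]{Tit}, and this weak form of the law holds for a positive proportion of them \cite{Sel,Tru}. Whether Gram's law itself holds infinitely often has remained open (see \cite{Tru,HH}), to our knowledge even on the Riemann hypothesis.

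Information about simplicity or spacing of the zeros does not answer this question directly. More than two thirds of the zeros are now known to be simple and on the critical line \cite{AF}. However, for small $\varepsilon_n>0$, the points
\begin{equation}\label{eq:example}
g_n+(-1)^n\varepsilon_n
\end{equation}
are simple and almost evenly spaced, and they violate the law in every interval. One also needs to know where the zeros lie relative to the Gram points.

We obtain this information from linear statistics. Bourgade and Kuan \cite{BK} showed how to evaluate $\sum_\gamma f(\gamma)$, a sum over the ordinates of the zeros, when $f$ is not analytic. They extend $f$ off the critical line by the Helffer-Sj\"ostrand calculus \cite{HS}, and there replace $\zeta'/\zeta$ by Selberg's smoothed sum over primes. For test functions varying slowly compared with the mean spacing, this gives Gaussian fluctuations governed by the $\mathrm{H}^{1/2}$-norm. Proposition \ref{prop:explicit} below recovers a known bound in this way, for test functions whose period is one Gram interval. Our main result requires no hypothesis.

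\begin{theorem}\label{thm:1}
For all large $N$, there are at least $3\cdot10^{-4}N$ positive integers $n\le N$ such that $Z$ has exactly one zero in $[g_n,g_{n+1}]$, and this zero is simple and lies in the open interval.
\end{theorem}

Like Hutchinson's definition, this theorem concerns zeros on the critical line. It does not exclude further zeros off the line with ordinates in the same interval. On the Riemann hypothesis there are no such zeros, and a shorter argument gives a larger proportion.

\begin{theorem}\label{thm:2}
Assume the Riemann hypothesis. For all large $N$, there are at least $N/20$ positive integers $n\le N$ such that $(g_n,g_{n+1}]$ contains exactly one ordinate of a zero of $\zeta$, counted with multiplicity.
\end{theorem}

Neither constant is optimized, and both are far from the conjectured value. We make no claim about the index of the zero, which is the subject of a different statement also called Gram's law \cite{Kor}.

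Both proofs bound the indicator function of the law from below, using a linear term minus a quadratic one (Section 3). For Theorem \ref{thm:2}, the linear term is $\sum_\gamma\cos2\vartheta(\gamma)$. It detects (\ref{eq:example}), and we estimate it by an approximate explicit formula (Section 2). The quadratic term is given by Montgomery's theorem \cite{Mon}, the microscopic counterpart of the $\mathrm{H}^{1/2}$ variance. For Theorem \ref{thm:1} we average over the midpoints of the Gram intervals, which are zeros of an analytic function and lie on the critical line unconditionally. A smoothed M\"obius sum then serves as a mollifier, and Conrey's mean value theorem \cite{Con,You} replaces Montgomery's.

Three further devices come from earlier work. Sums over Gram points were written as sums of residues by Kalpokas and Steuding \cite{KS}. Taking the real part of a mollifier, without which our numerical inequality would fail, is a form of the two-piece mollifier of Michel and VanderKam \cite{MV}. Inequalities of Wirtinger type were applied to the zeros of $Z$ by Hall \cite{Hal}.

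\section{Explicit formulas at the Gram frequency}

Throughout, $T$ is large, $L=\log T$, and $\phi$ is a fixed nonzero smooth function with compact support in $(1,2)$ and $0\le\phi\le1$. We write $U\ll V$ for $U=\OO(V)$, $\sinc x=\sin(\pi x)/(\pi x)$, and $s=\frac12+y+\ii t$. Let $\chi(s)=\zeta(s)/\zeta(1-s)$ and $\omega=-\chi'/\chi$. On the critical line, $\chi=e^{-2\ii\vartheta(t)}$ and $\omega=2\vartheta'(t)$. For bounded $y$ and $t\asymp T$, Stirling's formula gives
\begin{equation}\label{eq:stirling}
\omega(s)=L+\OO(1),\qquad \omega^{(j)}(s)\ll T^{-j}\quad(j\ge1),\qquad |\chi(s)|=e^{-y(L+\OO(1))}.
\end{equation}
It also gives $2\vartheta(t)=t\log\frac t{2\pi}-t-\frac\pi4+\OO(1/t)$, an expansion which may be differentiated.

For a fixed integer $J\ge1$, extend the cutoff by
$$
\Phi(s)=\sum_{j=0}^J\frac{\phi^{(j)}(t/T)}{j!}\Big(\frac{-\ii y}{T}\Big)^j,
\qquad\text{and set}\qquad
I_y(G)=\frac1{2\pi}\int(\Phi G)(\tfrac12+y+\ii t)\,\rd t .
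$$
With $\bar\partial=\frac12(\partial_y+\ii\partial_t)$, the sum for $\bar\partial\Phi$ telescopes, and $\bar\partial\Phi\ll|y|^JT^{-J-1}$. Let $G$ be meromorphic in the rectangle $y_1\le y\le y_2$, $T\le t\le2T$. Suppose that its poles are simple, lie on the critical line, and avoid the vertical sides. Stokes' theorem gives the Helffer-Sj\"ostrand formula
\begin{equation}\label{eq:HS}
\sum_{\text{poles }\rho}\phi\Big(\frac{\im\rho}T\Big)\Res_\rho G
=I_{y_2}(G)-I_{y_1}(G)-\frac1\pi\iint G\,\bar\partial\Phi\,\rd y\,\rd t .
\end{equation}
In each application $y_1,y_2$ are fixed and $|G|\le T^C/|y|$ for a fixed $C$. We take $J\ge C$, so that the double integral is $\OO(1)$. In particular, for holomorphic $G$ the line of integration can be moved at the cost of $\OO(1)$. Note that $I_0$ does not depend on $J$.

The first formula is the analogue of the approximate explicit formula of \cite{BK} for an oscillating test function. The oscillation is carried by the holomorphic factor $\chi^{-1}$, whose growth is offset by the decay of Selberg's remainder. Let $\Lambda_T(n)=\Lambda(n)\min(1,\log(T^2/n)/L)$ for $n\le T^2$. The final bound below is not new (it also follows from the methods of \cite{Gon}).

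\begin{proposition}\label{prop:explicit}
Assume the Riemann hypothesis, and let $f(t)=\phi(t/T)e^{2\ii\vartheta(t)}$. Then
$$
\sum_\gamma f(\gamma)=-\frac1{2\pi}\sum_{n\le T^2}\frac{\Lambda_T(n)}{\sqrt n}\int f(t)n^{-\ii t}\,\rd t+\OO(T)=\OO(T).
$$
\end{proposition}

\begin{proof}
Apply (\ref{eq:HS}) to $G=\chi^{-1}\zeta'/\zeta$, with $y_1=-1$ and $y_2=\frac14$. In this strip $\zeta'/\zeta\ll L/|y|$ by \cite[Theorem 9.6(A)]{Tit}, so $I_{-1}(G)\ll L$. Selberg's formula \cite[Theorem 14.20]{Tit} reads
\begin{align*}
\frac{\zeta'}{\zeta}(s)={}&-\sum_{n\le T^2}\frac{\Lambda_T(n)}{n^s}
+\frac1L\sum_\rho\frac{T^{\rho-s}-T^{2(\rho-s)}}{(\rho-s)^2}\\
&+\frac{T^{2(1-s)}-T^{1-s}}{L(1-s)^2}
+\frac1L\sum_{q\ge1}\frac{T^{-2q-s}-T^{-2(2q+s)}}{(2q+s)^2}.
\end{align*}
On $y=\frac14$ we have $\sum_\rho|\rho-s|^{-2}\ll L$, so the last three terms are $\OO(T^{-1/4})$, while $\chi^{-1}\ll T^{1/4}$. They contribute $\OO(T)$. Moving the finite sum back to $y=0$ proves the first equality.

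The phase $2\vartheta(t)-t\log n$ has second derivative $\asymp1/T$, so each integral is $\OO(\sqrt T)$, and the terms $n\le T$ contribute $\OO(T)$. For $n>T$ the first derivative exceeds $1$ in absolute value. Two integrations by parts then bound the integral by $\OO(1/T)$, and these terms contribute $\OO(1)$.
\end{proof}

No hypothesis is made in the rest of this section. Define $t_n$ by $\vartheta(t_n)=\pi(n+\frac12)$, and let $s_n=\frac12+\ii t_n$. By (\ref{eq:stirling}), in a fixed strip and for $t\asymp T$ we have $|1+\chi|\gg|y|$. Hence the zeros of $1+\chi$ there are exactly the $s_n$, and they are simple. Their linear statistics satisfy the following explicit formula.

\begin{lemma}\label{lem:midpoints}
Fix $\nu_+,\nu_-\ge0$. Let $F$ be holomorphic for $T\le t\le2T$. Assume that, in every fixed strip, $F\ll T^{2+\nu_+y}$ for $y\ge0$ and $F\ll T^{2+\nu_-|y|}$ for $y\le0$. Then
$$
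\sum_n\phi(t_n/T)F(s_n)=\sum_{-\nu_-\le k\le\nu_+}(-1)^kI_0(\omega\chi^kF)+\OO(1).
$$
\end{lemma}

\begin{proof}
Apply (\ref{eq:HS}) to $G=F\chi'/(1+\chi)$, with $y_2=-y_1=Y$. We have
$$
\frac{\chi'}{1+\chi}=\omega\sum_{k\ge1}(-\chi)^k\quad(y=Y),\qquad
\frac{\chi'}{1+\chi}=-\omega\sum_{k\le0}(-\chi)^k\quad(y=-Y).
$$
The terms with $k>\nu_+$ or $k<-\nu_-$ contribute $\OO(LT^{3-cY})$, where $c=\min_\pm(\lfloor\nu_\pm\rfloor+1-\nu_\pm)>0$. Take $Y=4/c$, and move the remaining terms to $y=0$.
\end{proof}

Fix $0<\eta<\frac12$, let $X=T^\eta$, and define
$$
M(s)=\sum_{k\le X}\frac{\lambda_k}{k^s},\qquad
\lambda_k=\mu(k)P\Big(\frac{\log(X/k)}{\log X}\Big),\qquad P(u)=\frac{2u+u^3}3,
$$
with $\lambda_k=0$ for $k>X$. For complex $\alpha,\beta\ll1/L$, put
\begin{gather*}
F_1(s)=\zeta(s+\alpha)M(s),\qquad F_2(s)=\zeta(s+\alpha)\zeta(s+\beta)M(s)^2,\\
F_3(s)=\zeta(s+\alpha)\zeta(1-s+\beta)M(s)M(1-s).
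\end{gather*}
We use Conrey's theorem in the form of \cite[Lemma 3]{You}. If $0\le w\le1$ is smooth, supported in $[T/4,2T]$, and satisfies $w^{(j)}\ll(L/T)^j$, then uniformly in $\alpha,\beta\ll1/L$,
\begin{gather}
\int w(t)F_3(\tfrac12+\ii t)\,\rd t=c(\alpha,\beta)\int w+\OO(T/L),\label{eq:conrey}\\
c(\alpha,\beta)=1+\frac1\eta\int_0^1T^{-v(\alpha+\beta)}\rd v\int_0^1(P'-\eta\alpha LP)(P'-\eta\beta LP)\,\rd u .\notag
\end{gather}
We need averages over the midpoints instead. Write
$$
\langle U_n\rangle=\sum_n\phi(t_n/T)U_n\Big/\sum_n\phi(t_n/T).
$$

\begin{proposition}\label{prop:means}
Uniformly in $\alpha,\beta\ll1/L$,
$$
\langle F_1(s_n)\rangle=1+\oo(1),\qquad
\langle F_2(s_n)\rangle=1+\oo(1),\qquad
\langle F_3(s_n)\rangle=c(\alpha,\beta)+\oo(1).
$$
\end{proposition}

\begin{proof}
Lemma \ref{lem:midpoints} with $F=1$ gives $\sum\phi(t_n/T)=I_0(\omega)+\OO(1)\asymp TL$. For $y\ge0$, both $\zeta(s+\alpha)$ and $M(s)$ are $\OO(T^{1/2})$. For $y\le0$ they are $\OO(T^{1/2+|y|})$ and $\OO(T^{1/2+\eta|y|})$ respectively. As $2\eta<1$, the lemma leaves the modes
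$$
k=0,-1\ \text{ for }F_1,\qquad k=0,-1,-2\ \text{ for }F_2,\qquad k=0,\pm1\ \text{ for }F_3 .
$$
The mode $k=0$ of $F_3$ is given by (\ref{eq:conrey}), with $w(t)=2\vartheta'(t)\phi(t/T)/L$. We show that the other two zero modes are $I_0(\omega)+\OO(1)$, and that all nonzero modes are $\oo(TL)$.

\medskip
{\it First step.} Let $\tau(m)=\sum_{de=m}d^{-\alpha}e^{-\beta}$. We claim that the three sums
\begin{equation}\label{eq:three}
M(1+\alpha),\qquad
\sum_{h,k}\frac{\lambda_h\lambda_k\tau(hk)}{hk},\qquad
\sum_{h,m}\frac{\lambda_h\lambda_{hm}\tau(m)}{hm}
\end{equation}
are $\OO(L^{-1}\log L)$. Fix $C\ge1$ with $|\alpha|,|\beta|\le C/(2L)$. Then
$$
\lambda_k=\frac{\mu(k)}{2\pi\ii}\int_{\re z=C/L}k^{-z}\widetilde P(z)\,\rd z,\qquad
\widetilde P(z)=\frac{2X^z}{3z^2\log X}+\frac{2X^z}{z^4\log^3X}\ll\frac1{L|z|^2}.
$$
Let $\ell(z)=\log(1+|z|)$. For $\re z>0$ we have the classical bounds $1/\zeta(1+z)\ll\ell(z)$ and $\zeta(1+z)\ll|z|^{-1}+\ell(z)$. Inserting the integral for each $\lambda$ in (\ref{eq:three}) produces, respectively, the absolutely convergent Dirichlet series
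\begin{align*}
1/\zeta(1+z+\alpha)&\ll\ell(z),\\
\prod_p\Big(1-\frac{\tau(p)}{p^{1+z}}-\frac{\tau(p)}{p^{1+z'}}+\frac{\tau(p^2)}{p^{2+z+z'}}\Big)&\ll\ell(z)^2\ell(z')^2,\\
\prod_p\Big(1+\frac1{p^{1+z+z'}}-\frac{\tau(p)}{p^{1+z'}}\Big)&\ll|\zeta(1+z+z')|\,\ell(z')^2 .
\end{align*}
Here each Euler factor was compared with that of a quotient of zeta functions, up to a factor $1+\OO(p^{-2})$. On the line of integration, $|z|^{-2}$, $\ell(z)|z|^{-2}$ and $\ell(z)^2|z|^{-2}$ have integrals $\OO(L)$, $\OO(\log L)$ and $\OO(1)$. Moreover
$$
\int|\zeta(1+z+z')|\frac{\ell(z')^2}{|z'|^2}\,|\rd z'|\ll\log L+\ell(z).
$$
The claim follows.

\medskip
{\it Second step.} Let $D(s)=\sum d_mm^{-s}$ be a product of a bounded number of factors $\zeta(s+\OO(1/L))$ and $M(s)$. Let $Q(s)=\sum q_kk^{-s}$ be $1$, $M$ or $M^2$, and let $\varrho$ be holomorphic with $\varrho^{(j)}\ll LT^{-j}$ for all $j\ge0$. Then
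\begin{equation}\label{eq:diagonal}
I_0\big(\varrho(s)D(s)Q(1-s)\big)=\big(I_0(\varrho)+\OO(1)\big)\sum_k\frac{d_kq_k}k+\OO(1).
\end{equation}
Indeed, move to $y=1$ and expand the product. If $m\ne k$ and $q_k\neq0$, then $T|\log(m/k)|\gg T^{1-2\eta}$, so repeated integration by parts makes these terms negligible. Moving to $y=-1$ instead gives the same formula for $D(1-s)Q(s)$.

With $Q=1$ and $\varrho=\omega$, this evaluates the zero modes of $F_1$ and $F_2$. Next, by (\ref{eq:stirling}), the ratios $(\chi(s+\alpha)/\chi(s))^{\pm1}$ have $j$-th derivative $\OO(T^{-j})$ for all $j\ge0$. Up to such ratios, the functional equation turns $\chi^{-1}F_1$, $\chi^{-2}F_2$, $\chi F_3$ and $\chi^{-1}F_3$ into
\begin{gather*}
\zeta(1-s-\alpha)M(s),\qquad \zeta(1-s-\alpha)\zeta(1-s-\beta)M(s)^2,\\
\zeta(s+\alpha)\zeta(s-\beta)M(s)M(1-s),\qquad
\zeta(1-s-\alpha)\zeta(1-s+\beta)M(1-s)M(s).
\end{gather*}
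In each case the sum in (\ref{eq:diagonal}) is one of (\ref{eq:three}), with $\pm\alpha,\pm\beta$ in place of $\alpha,\beta$. These four modes are therefore $\OO(T\log L)$.

\medskip
{\it Third step.} It remains to bound $I_0(\omega\chi^{-1}F_2)$. Write $F_2=\sum c_mm^{-s}$, where $|c_m|\le d_4(m)m^{\OO(1/L)}$. Move to $y=1$, discard the terms $m>T^{10}$, and move back, all at the cost of $\OO(1)$. By stationary phase at $t=2\pi m$,
$$
I_0(\omega\chi^{-1}m^{-s})=e^{-2\pi\ii m}\phi(2\pi m/T)\log m+\OO(L/T)\qquad(T/10\le m\le T).
$$
For the other $m$, the derivative of the phase is bounded away from $0$, and the integral is smaller than any power of $T$. With $V(x)=\phi(2\pi x/T)\log x$, we obtain
$$
I_0(\omega\chi^{-1}F_2)=\sum_mc_mV(m)+\OO(\sqrt T)=\frac1{2\pi\ii}\int_{\re z=2}F_2(z)\widetilde V(z)\,\rd z+\OO(\sqrt T),
$$
where the Mellin transform satisfies $\widetilde V(z)\ll LT^{\re z}(1+|z|)^{-10}$. Move the line to $\re z=\frac12$, where the integral is $\OO(LT^{1/2+\eta})$. The poles crossed lie inside the circle $|z-1|=C/L$. On this circle the two zeta factors are $\OO(L)$, so $F_2\ll(\log L)^2$ by the first step. The residues are thus $\OO(T(\log L)^2)=\oo(TL)$.
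\end{proof}

\section{Gram's law}

We begin with two deterministic criteria for an interval to contain a single zero. The first is stated in terms of the positions of the zeros. Let $\delta=4/25$ and
$$
\kappa(x)=\int_{-1/2}^{1/2}(1+2\delta\cos2\pi u)\cos(2\pi ux)\,\rd u
=\Big(1+\frac{2\delta x^2}{1-x^2}\Big)\sinc x,\qquad K=\kappa^2 .
$$
Note that $\kappa(0)=1$, and that $\kappa>0$ on $[-1,1]$.

\begin{lemma}\label{lem:cluster}
For any $m\ge0$ and $x_1,\dots,x_m\in[0,1]$,
$$
\mathbf 1_{m=1}\ \ge\ \sum_j\Big(\frac25-\frac35\cos2\pi x_j\Big)-\sum_{j\ne k}K(x_j-x_k).
$$
\end{lemma}

\begin{proof}
Let $v(x)=\frac25-\frac35\cos2\pi x$. Since $v\le1$, the cases $m\le1$ are clear. For $m\ge2$ it is enough to prove $2K(x-x')\ge v(x)+v(x')$ on $[0,1]^2$. Indeed, the nonnegative sum $\sum_{j\neq k}K(x_j-x_k)$ is then at least $(m-1)\sum v(x_j)$, hence at least $\sum v(x_j)$.

With $d=|x-x'|$, we have $\frac12(v(x)+v(x'))=\frac25-\frac35\cos\pi(x+x')\cos\pi d$ and $-1\le\cos\pi(x+x')\le\cos\pi d$. So we need
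$$
\kappa(d)^2\ge\tfrac25+\tfrac35\cos\pi d\quad(0\le d\le\tfrac12),\qquad
\kappa(d)^2+\tfrac35\cos^2\pi d\ge\tfrac25\quad(\tfrac12\le d\le1).
$$
The probability density $1+2\delta\cos2\pi u$ gives $(2\pi u)^2$ the mean $\pi^2/3-4\delta<2.65$. Thus $\kappa(d)\ge1-1.325d^2$, and for $d\le\frac12$,
$$
\kappa(d)^2\ge1-2.65d^2+1.75d^4\ge1-2.96d^2+2.44d^4\ge\tfrac25+\tfrac35\cos\pi d .
$$

For $d\ge\frac12$, let $c=-\cos\pi d\ge0$. As $\cos2\pi ud\ge-c$ for $|u|\le\frac12$, we have $\kappa''\le2.65c$. Hence $\kappa+rc$ is concave on $[\frac12,1]$ whenever $r\ge\frac38$. From $\kappa(\frac12)>0.704$, $\kappa(\frac23)>0.519$ and $\kappa(1)=0.16$ we deduce
$$
\kappa+\tfrac38c\ge0.704\ \text{ on }[\tfrac12,\tfrac23],\qquad
\kappa+\tfrac34c\ge0.89\ \text{ on }[\tfrac23,1].
$$
By the Cauchy-Schwarz inequality, $\kappa^2+\frac35c^2\ge(\kappa+rc)^2/(1+\frac53r^2)$. This concludes the proof, because $\frac{64}{79}(0.704)^2$ and $\frac{16}{31}(0.89)^2$ both exceed $\frac25$.
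\end{proof}

The second criterion uses the values of a function instead of its zeros. For $f$ holomorphic near the closed unit disc, let
$$
a(f)=\frac{f(\frac12)-f(-\frac12)}2,\qquad b(f)=\frac{f(\frac12)+f(-\frac12)}2,
$$
and for $|x|<1$ let
\begin{equation}\label{eq:R}
\mathcal Rf(x)=\frac1{2\pi\ii}\oint_{|z|=1}\frac{\pi f(z)}{\cos\pi z}\frac{\rd z}{(z-x)^2}
=\Big(\frac{\pi f(x)}{\cos\pi x}\Big)'-\frac{f(\frac12)}{(\frac12-x)^2}+\frac{f(-\frac12)}{(\frac12+x)^2}.
\end{equation}
We compare $f$ with $e(x)=\sin\pi x$ through
$$
\psi(x)=\tfrac12(\tfrac14-x^2)\,\mathcal R(f-e)(x),\qquad
\Psi(f)=\frac14\int_{-1/2}^{1/2}\psi'(x)^2\,\rd x .
$$

\begin{lemma}\label{lem:criterion}
Suppose that $f$ is real on $[-1,1]$ and that
$$
W(f):=2a(f)-1-b(f)^2-\tfrac34\Psi(f)>0 .
$$
Then $f$ has exactly one zero in $[-\frac12,\frac12]$, and this zero is simple and interior.
\end{lemma}

\begin{proof}
We suppose that the conclusion fails, and show that $W\le0$. Let $u_\pm=\pm f(\pm\frac12)=a\pm b$. If $\min(u_+,u_-)\le0$, then $a\le|b|$, so $2a-1\le b^2$ and we are done.

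Otherwise let $h=\sqrt{u_+u_-}$, so that $a=\sqrt{b^2+h^2}$. On $(-\frac12,\frac12)$, the function $\pi f(x)/\cos\pi x$ goes from $-\infty$ to $+\infty$. If its derivative were positive throughout, the conclusion would hold. Hence, for some $x$ in this interval,
$$
0\ge\frac{u_+}{(\frac12-x)^2}+\frac{u_-}{(\frac12+x)^2}+\mathcal Rf(x)
\ge\frac{2h}{\frac14-x^2}+\mathcal Re(x)+\mathcal R(f-e)(x).
$$
We have $\mathcal Re(x)=\sum(k-x)^{-2}$, where $k$ runs over $\mathbb Z+\frac12$ with $|k|>1$. This function is even and convex, so it is at least $\pi^2-8>\frac85$. Put $r=1-4x^2\in(0,1]$ and multiply the last display by $r/8$. This gives $h+r/5\le|\psi(x)|$.

On the other hand $\psi(\pm\frac12)=0$, and the Cauchy-Schwarz inequality on each side of $x$ gives $\psi(x)^2\le(\frac14-x^2)\int\psi'^2=r\Psi$. Therefore
$$
\Psi\ge\frac{(h+r/5)^2}r\ge h^2+\tfrac25h .
$$
If $h\le1$, then $2a-1-b^2\le a^2-b^2=h^2\le\frac34(h^2+\frac25h)$. If $h\ge1$, then $2a\le2h+b^2$, so $2a-1-b^2\le2h-1\le\frac34(h^2+\frac25h)$; the last inequality holds because $1.7^2<3$. In both cases $W\le0$.
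\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
List the positive ordinates $\gamma_j$ with multiplicity, and let $N(T)\sim TL/(2\pi)$ be their number up to height $T$. In Proposition \ref{prop:explicit}, let $\phi$ approach the indicator function of $(1,2)$, and sum over dyadic intervals. This gives
\begin{equation}\label{eq:phase}
\sum_{\gamma_j\le T}\cos2\vartheta(\gamma_j)=\oo(N(T)).
\end{equation}

The Fourier transform $\widehat K(u)=\int K(x)e^{-2\pi\ii ux}\rd x$ is Lipschitz and supported in $[-1,1]$. For such a function, Montgomery's theorem (\cite{Mon}, and \cite{GM} for the uniformity up to $|u|=1$) states that
$$
\frac1{N(T)}\sum_{\gamma_j,\gamma_k\le T}K\Big(\frac{L}{2\pi}(\gamma_j-\gamma_k)\Big)\frac4{4+(\gamma_j-\gamma_k)^2}
\longrightarrow\widehat K(0)+\int|u|\widehat K(u)\,\rd u .
$$
Here $\widehat K(0)=1+2\delta^2$, and
$$
\int|u|\widehat K(u)\,\rd u=\iint_{[-\frac12,\frac12]^2}|u-u'|(1+2\delta\cos2\pi u)(1+2\delta\cos2\pi u')\,\rd u\,\rd u'
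=\frac13-\frac{2\delta+\delta^2}{\pi^2}.
$$
After removal of the terms $j=k$, the limit is
\begin{equation}\label{eq:energy}
\frac13+2\delta^2-\frac{2\delta+\delta^2}{\pi^2}<0.3496 .
\end{equation}

For each Gram interval $(g_n,g_{n+1}]\subset(T/L,T]$, apply Lemma \ref{lem:cluster} to the points $x_j=\vartheta(\gamma_j)/\pi-n$, where $\gamma_j$ runs over the ordinates in the interval. For two of these ordinates, $\frac L{2\pi}(\gamma_j-\gamma_k)=x_j-x_k+\oo(1)$ uniformly. As $K$ is continuous and positive on $[-1,1]$, the corresponding term of Montgomery's sum is $(1+\oo(1))K(x_j-x_k)$. All other terms of that sum are nonnegative, and our intervals miss only $\OO(T)$ ordinates up to height $T$. By (\ref{eq:phase}) and (\ref{eq:energy}), at least $(0.4-0.3496+\oo(1))N(T)$ of the intervals contain exactly one ordinate. Finally take $T=g_{N+1}$, so that $N(T)\sim N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
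For $T\le t_n\le2T$ and complex $|x|\le2$, define $t_n(x)$ near $t_n$ by $\vartheta(t_n(x))=\pi(n+\frac12+x)$. By (\ref{eq:stirling}), it is holomorphic in $x$, and $t_n(x)=t_n+\frac{2\pi}L(x+\OO(1/L))$. Let
$$
f_n(x)=(-1)^{n+1}Z(t_n(x))\,\re M(s_n).
$$
The map $x\mapsto t_n(x)$ is a diffeomorphism from $[-\frac12,\frac12]$ onto $[g_n,g_{n+1}]$. By Lemma \ref{lem:criterion}, every $n$ with $W(f_n)>0$ has the property stated in the theorem. We compute the average of $W(f_n)$.

\medskip
{\it First step.} We show that, uniformly for $|x|,|x'|\le1$,
\begin{equation}\label{eq:covariance}
\langle f_n(x)\rangle\to e(x),\qquad
\big\langle(f_n-e)(x)\,(f_n-e)(x')\big\rangle\to(A+4Bxx')\sinc(x-x'),
\end{equation}
where
$$
A=\frac1{2\eta}\int_0^1P'^2=\frac{49}{90\eta},\qquad
B=\frac{\pi^2\eta}2\int_0^1P^2=\frac{239\pi^2\eta}{1890}.
$$
Write $U^*(x)=\overline{U(\bar x)}$. Then $f_n=\frac12(U_n+U_n^*)$, with
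$$
U_n(x)=-\ii e^{\ii\pi x}\zeta(\tfrac12+\ii t_n(x))M(s_n).
$$
Let $H_n(x)=\zeta(s_n+2\pi\ii x/L)M(s_n)$. Proposition \ref{prop:means} with $\beta=\bar\alpha$ gives $\langle|H_n(x)|^2\rangle\ll1$ for $|x|\le3$. By Cauchy's formula, $\langle\sup_{|x|\le2}|H_n'(x)|^2\rangle\ll1$. On $|x|\le1$ we can therefore replace $U_n(x)$ by $-\ii e^{\ii\pi x}H_n(x)$, with an error of mean square $\OO(L^{-2})$.

Proposition \ref{prop:means} now gives $\langle U_n(x)\rangle\to-\ii e^{\ii\pi x}$ and $\langle U_n(x)U_n(x')\rangle\to-e^{\ii\pi(x+x')}$. With $\alpha=2\pi\ii x/L$ and $\beta=-2\pi\ii x'/L$, and since $\int_0^1PP'=\frac12$, it also gives
\begin{align*}
\langle U_n(x)U_n^*(x')\rangle&\to e^{\ii\pi(x-x')}+\big(2A+8Bxx'-\ii\pi(x-x')\big)\sinc(x-x')\\
&=\cos\pi(x-x')+2(A+4Bxx')\sinc(x-x').
\end{align*}
Hence $\langle f_n(x)\rangle\to\sin\pi x$ and
$$
\langle f_n(x)f_n(x')\rangle\to\sin\pi x\sin\pi x'+(A+4Bxx')\sinc(x-x'),
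$$
which proves (\ref{eq:covariance}). Evaluating at $\pm\frac12$, we obtain
\begin{equation}\label{eq:ab}
\langle a(f_n)\rangle\to1,\qquad
\langle(a(f_n)-1)^2\rangle\to\frac{A+B}2,\qquad
\langle b(f_n)^2\rangle\to\frac{A+B}2 .
\end{equation}

\medskip
{\it Second step.} We compute the average of $\Psi(f_n)$. For $k\in\mathbb Z+\frac12$, let $e_k(x)=\cos(\pi x)/(\pi(k-x))$. The sampling formula $\sinc(x-x')=\sum_ke_k(x)e_k(x')$ holds locally uniformly. For $k=\pm\frac12$, the operator $\mathcal R$ annihilates $e_k$ and $xe_k$. For $|k|>1$ it maps them to $(k-x)^{-2}$ and $k(k-x)^{-2}$. Moreover,
$$
\frac{\rd}{\rd x}\,\frac{\frac14-x^2}{2(k-x)^2}=\frac{\frac14-kx}{(k-x)^3}.
$$
The contour integral in (\ref{eq:R}) allows us to apply $\mathcal R$ and its derivative to both variables in (\ref{eq:covariance}). This yields
$$
\langle\Psi(f_n)\rangle\to\frac14\sum_{|k|>1}(A+4Bk^2)\int_{-1/2}^{1/2}\frac{(\frac14-kx)^2}{(k-x)^6}\,\rd x .
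$$
Let $D=k^2-\frac14$. Writing $\frac14-kx=k(k-x)-D$, one finds that the integral equals $\frac1{12D^2}+\frac1{30D^3}$. Each value $D=j(j+1)$, $j\ge1$, occurs twice, and
$$
\sum_{j\ge1}D^{-1}=1,\qquad\sum_{j\ge1}D^{-2}=\frac{\pi^2}3-3=:\sigma_2,\qquad\sum_{j\ge1}D^{-3}=10-\pi^2=:\sigma_3 .
$$
Since $A+4Bk^2=A+B+4BD$, we conclude that
\begin{equation}\label{eq:Psi}
\langle\Psi(f_n)\rangle\to(A+B)\Big(\frac{\sigma_2}{24}+\frac{\sigma_3}{60}\Big)+B\Big(\frac16+\frac{\sigma_2}{15}\Big).
\end{equation}

\medskip
{\it Conclusion.} At $\eta=\frac12$ we have $A=1.0888\ldots$ and $B=0.6240\ldots$. Then $(A+B)/2=0.8564\ldots$, and the right side of (\ref{eq:Psi}) is $0.1404\ldots$. Fix $\eta<\frac12$ so close to $\frac12$ that these two quantities are below $0.857$ and $0.141$. By (\ref{eq:ab}) and (\ref{eq:Psi}), for large $T$,
$$
\langle W(f_n)\rangle\ge1-0.857-\tfrac34\cdot0.141>0.037,\qquad
\langle(2a(f_n)-1)^2\rangle\le1+4\cdot0.857<4.43 .
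$$
Since $W\le(2a-1)\mathbf 1_{W>0}$, the Cauchy-Schwarz inequality gives
$$
\langle\mathbf 1_{W(f_n)>0}\rangle\ge\frac{0.037^2}{4.43}>3.09\cdot10^{-4}.
$$
Choose $\phi$ with $\int\phi>0.99$. For all large $T$, a proportion at least $3.05\cdot10^{-4}$ of the $n$ with $T<t_n\le2T$ then have the required property. Summing over dyadic intervals completes the proof.
\end{proof}

\end{document}
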